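# Wannier bases without periodicity: existence in three dimensions, removal of fragile topology, and the sharp localization threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every time-reversal symmetric gapped insulator in dimension $d\le3$ has an exponentially localized orthonormal Wannier basis. No periodicity, ergodicity or smallness of disorder is assumed, and continuum models are included. For bulk insulators in $d\le3$ we also find the exact obstruction without time reversal, and the exact obstruction to a basis of Kramers pairs.

In every dimension, we show that a finite symmetry group supports no fragile topology in the bulk. We also show that every fragile band structure of every magnetic space group becomes atomic in a larger unit cell.

Finally, uniformly bounded moments of order greater than $d$ imply the existence of an exponentially localized basis, whereas order $d$ is attainable for every bulk insulator. This disproves the endpoint case of the localization dichotomy conjecture.

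## 1. Results

### 1.1 Setting

A *space* is a Hilbert space with a projection-valued measure $\chi$ on $\mathbb R^d$, such as $L^2(\mathbb R^d;\mathbb C^n)$ or $\ell^2(\mathbb Z^d;\mathbb C^n)$. Let $X$ be its position operator. For $x,y\in\mathbb Z^d$ put $\chi_x=\chi(x+[0,1)^d)$ and $T_{xy}=\chi_xT\chi_y$. An operator between spaces is *local* if, for some $C,\mu>0$,
$$\|T_{xy}\|\le Ce^{-\mu|x-y|}.\tag{1}$$

An *insulator* is a local orthogonal projection $P$ with $\sup_x\operatorname{Tr}P_{xx}<\infty$. Examples are the gapped Fermi projections of short-range lattice Hamiltonians and of magnetic Schrödinger operators (see [MMP, §2]). We call $P$ *space-filling* if $\inf_z\|\chi(B(z,r))P\|>0$ for some $r$. This means that the material has no arbitrarily large voids.

A *Wannier basis* is an orthonormal basis $(\psi_\alpha)$ of $\operatorname{Ran}P$, with centres $\gamma_\alpha\in\mathbb R^d$, such that
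$$\sup_\alpha\|e^{\mu'|X-\gamma_\alpha|}\psi_\alpha\|<\infty\quad\text{for some }\mu'>0.$$
An orthonormal basis is *$s$-localized* if instead $\sup_\alpha\|\langle X-\gamma_\alpha\rangle^s\psi_\alpha\|<\infty$, where $\langle x\rangle=(1+|x|^2)^{1/2}$.

A *time reversal* is an antiunitary $\Theta$ that commutes with $\chi$ and satisfies $\Theta^2=\pm1$.

### 1.2 What was known

**Existence.** For periodic insulators in $d\le3$, translation-covariant Wannier bases exist exactly when the Chern numbers vanish. In particular they exist under time reversal [Pa, BPCMM].

The non-periodic problem goes back to Kohn–Onffroy [KO] and to Nenciu–Nenciu [NN], who solved it for $d=1$. Lu, Stubbs and Watson [LSW] treated higher dimensions under additional gap assumptions on projected position operators. Bols [Bo] recently proved that an insulator on $\ell^2(\mathbb Z^2;\mathbb C^n)$ has a Wannier basis if and only if its Chern number vanishes. I know of no general existence theorem for $d=3$.

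**Fragile topology.** Po, Watanabe and Vishwanath [PWV] discovered obstructions to symmetric Wannier bases that disappear when atomic bands are added. Becker, Tao and Yang [BTY], the starting point of this work, made this rigorous for periodic systems in $d\le3$ with the symmetry $Iu(x)=\overline{u(-x)}$. The preprint [TR] finds that symmetry-indicated fragile phases of the two-dimensional wallpaper groups are trivialized by enlarging the unit cell.

**Thresholds.** For $d=2$, the localization dichotomy conjecture [MMP, LS2] asserts that the following are equivalent:

- (a) a Wannier basis exists;
- (b) a $1$-localized basis exists;
- (c) the Chern marker vanishes.

For covariant bases of periodic systems this is a theorem [MPPT]. In general, Lu and Stubbs showed that an $s$-localized basis gives (c) if $s>1$ [LS2] and gives (a) if $s>5/2$ [LS1]. In any dimension, $s>d/2$ implies triviality in Roe algebra K-theory [RP]. On the lattice, superpolynomial decay implies (a) [Bo].

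### 1.3 New results

**Theorem A.** *Let $d\le3$. Every insulator commuting with a time reversal $\Theta$ has a Wannier basis. If $\Theta^2=1$, it can be chosen with $\Theta\psi_\alpha=\psi_\alpha$.*

To state the general criterion, put $\Lambda_j=\chi(\{x_j\ge a_j\})$ for $a=(a_1,a_2)$. For $d=2$ the Hall conductance is
$$\sigma(P)=2\pi i\operatorname{Tr}[P\Lambda_1P,P\Lambda_2P].$$
For $d=3$, let $a\in\mathbb Z^2$ and let $J=[b,b')$ have integer endpoints. The Hall conductance of the slab $x_3\in J$ is
$$\sigma_3(P;a,J)=2\pi i\operatorname{Tr}\big(\chi(\{x_3\in J\})\,[P\Lambda_1P,P\Lambda_2P]\big).$$
Define $\sigma_1,\sigma_2$ by permuting the axes.

**Theorem B.** *Let $P$ be an insulator.*

1. *If $d=2$, then $P$ has a Wannier basis if and only if $\sigma(P)=0$. The Chern marker exists and equals $\sigma(P)$.*
2. *If $d=3$ and $P$ is space-filling, then $P$ has a Wannier basis if and only if $\sup_{j,a,J}|\sigma_j(P;a,J)|<\infty$.*
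3. *Suppose $P$ commutes with a time reversal with $\Theta^2=-1$. Let $d=2$, or let $d=3$ and $P$ be space-filling. Then $P$ has a Wannier basis of Kramers pairs $\psi,\Theta\psi$ if and only if its strong $\mathbb Z_2$ invariant (§5.3) vanishes.*

Part 1 extends Bols's theorem to the continuum, by a different method.

To illustrate part 2, stack decoupled layers chosen from finitely many nonzero periodic models, with Chern numbers $c_n$. A Wannier basis exists exactly when the sums $\sum_{n\in J}c_n$ are bounded. Thus one Chern layer inside a trivial bulk is harmless. Layers with $c_n=1$ at $n=2^k$ are an obstruction, although their Hall conductance per unit thickness is zero. A single Chern layer in vacuum shows that part 2 needs the space-filling hypothesis.

A *symmetry group* is a group $G$ acting by unitaries and antiunitaries, including the scalar $i$, with the following properties.

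- There is a homomorphism $g\mapsto\bar g$ onto a discrete group $\bar G$ of isometries of $\mathbb R^d$, with $g\chi(S)g^{-1}=\chi(\bar gS)$.
- The elements of $\bar G$ have only finitely many linear parts. Let $p$ be their number.
- The kernel $N$ is finite, and is generated by scalars and possibly a time reversal.

This covers all magnetic point groups and space groups, with or without spin.

A Wannier basis is *$G$-symmetric* if the spans $W_z$ of its functions centred at $z$ satisfy $gW_z=W_{\bar gz}$. For a space group, this says that $P$ is a band representation. Call $P$ *stably atomic* if $P\oplus A$ has a $G$-symmetric Wannier basis for some auxiliary insulator $A$ that has one. Call $P$ *fragile* if it is stably atomic but has no such basis itself.

**Theorem C.** *Let $d$ be arbitrary, and let $P$ be a stably atomic insulator commuting with $G$.*

1. *If $G$ is finite and $P$ is space-filling, then $P$ has a $G$-symmetric Wannier basis.*
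2. *If $\bar G$ is a space group with lattice $\Gamma$, then $P$ has a $G'$-symmetric Wannier basis for some $N\subset G'\subset G$. Here $\bar G'$ is a dilated copy of $\bar G$, with the same point group and with lattice $n\Gamma$ for some $n$.*

**Theorem D.** *Let $P$ be an insulator in any dimension $d\ge1$.*

1. *If $P$ has an $s$-localized basis with $s>d/2$, then it has a Wannier basis.*
2. *If $P$ is space-filling, then it has a $(d/2)$-localized basis with exactly one function centred at each point of a lattice $\ell\mathbb Z^d$.*

In particular the lowest Landau level, whose Chern marker is $\pm1$, has a $1$-localized basis. This settles the dichotomy conjecture as stated above: (a) and (c) are equivalent, (b) implies neither, and (b) becomes equivalent to them when $s=1$ is replaced by any $s>1$.

We do not estimate the decay rate $\mu'$, and we do not treat mobility gaps.

**Method.** K-theory detects obstructions to localization [LT]. By itself, however, its vanishing produces a basis only after auxiliary orbitals are added. The central step is a cancellation theorem that removes these orbitals (§3). Cancellation fails in general for the relevant algebras [LW]. We prove it for projections containing $3^d$ copies of the system to be cancelled, and then arrange this hypothesis by making that system sparse.

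## 2. Preliminaries

### 2.1 Equivalence

We regard all spaces as real Hilbert spaces with an orthogonal group action. The group $N$ acts by a multiple of one real irreducible representation $\omega$, which we call an *orbital*. Auxiliary spaces are required to have the same $\omega$. Let $\mathbb F=\operatorname{End}_N(\omega)$. There are three cases:

- without time reversal, $\omega=\mathbb C$ and $\mathbb F=\mathbb C$;
- for $\Theta^2=1$, $\omega=\mathbb C$ and $\mathbb F=\mathbb R$;
- for $\Theta^2=-1$, $\omega=\mathbb C^2$ and $\mathbb F=\mathbb H$.

Fix a *tower* $G=G_0\supset G_1\supset\cdots\supset N$ in which the length of the shortest nonzero translation in $\bar G_k$ tends to infinity. For finite $G$, take $G_k=G$.

**Convention.** *Equivariant* means commuting with $G_k$ for some $k$. We may increase $k$ finitely many times during a proof.

For equivariant insulators, write $P\simeq Q$ if $V^*V=P$ and $VV^*=Q$ for a local equivariant $V$. Write $P\preceq Q$ if $Q\simeq P\oplus P'$ for some $P'$. Let $nP$ denote the direct sum of $n$ copies of $P$. A map $T:P\to Q$ means an operator with $T=QTP$. It has *range at most $r$* if $\chi(S)T\chi(S')=0$ whenever $\operatorname{dist}(S,S')>r$.

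**Lemma 1.**

1. *Local operators are closed under sums, products, adjoints and holomorphic functional calculus.*
2. *A local equivariant operator is a norm limit of equivariant operators of finite range.*
3. *Let $T:P\to Q$ be a norm limit of local equivariant operators. If $T$ is bounded below on $\operatorname{Ran}P$, then $P\preceq Q$. If it is also onto $\operatorname{Ran}Q$, then $P\simeq Q$.*

*Proof.* (1) Only the functional calculus needs proof, and this is the Combes–Thomas argument. Let $f$ be a bounded function on $\mathbb Z^d$ with small Lipschitz constant, acting as $\sum f(x)\chi_x$. Schur's test gives $\|e^fTe^{-f}-T\|\le C\operatorname{Lip}(f)$. Hence $e^f(z-T)^{-1}e^{-f}$ is uniformly bounded for $z$ on a contour avoiding the spectrum. So the resolvents satisfy (1) uniformly on the contour.

(2) Take a radial, compactly supported Lipschitz function $\eta$ with $\int\eta^2=1$, and put $\eta_z=\eta((X-z)/R)$. The operator $T_R=R^{-d}\int\eta_zT\eta_z\,dz$ is equivariant and has finite range. Moreover,
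$$T-T_R=R^{-d}\int\eta_z[\eta_z,T]\,dz$$
has blocks of norm at most $CR^{-1}\langle x-y\rangle\|T_{xy}\|$. So its norm is $O(1/R)$.

(3) Both hypotheses survive small perturbations, so we may assume that $T$ is local. Then $V=T(T^*T+1-P)^{-1/2}$ is local and equivariant, with $V^*V=P$. The projection $VV^*\le Q$ has range $\operatorname{Ran}T$. ∎

### 2.2 Atomic and free insulators

An *atomic insulator* is the identity on a space $\bigoplus_zW_z$, where $W_z$ is placed at $z$, $gW_z=W_{\bar gz}$, and the total dimension per unit cube is bounded.

The centres of any $s$-localized basis, $s>0$, have bounded density. Indeed, each $\psi_\alpha$ has half its mass within a fixed distance of $\gamma_\alpha$, while $\sum_\alpha\|\chi_x\psi_\alpha\|^2=\operatorname{Tr}P_{xx}$. It follows that **$P$ has a symmetric Wannier basis if and only if it is equivalent to an atomic insulator.** When $G$ contains $\Theta$, each $W_z$ has a real basis or a basis of Kramers pairs, according to the sign of $\Theta^2$.

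A *free orbit* at $z$ is the representation $\operatorname{Ind}_N^{G_k}\omega=\bigoplus_{gN}g\omega$, with the orbital $g\omega$ placed at $\bar gz$. We think of it as located at a point of the metric space $\mathbb R^d/G_k$. The point $z$ may have a nontrivial stabilizer. An atomic insulator is *free* if it is a direct sum of free orbits. We use three facts.

**(F1)** Moving all free orbits by uniformly bounded distances gives an equivalent insulator.

**(F2)** A free insulator stays free when $k$ increases. An atomic insulator whose sites have trivial stabilizers in $\bar G_k$ is free.

**(F3)** Every atomic $A$ has an atomic complement $A'$ such that $A\oplus A'$ is free. One needs at most $\dim W_z$ free orbits for each orbit of sites $z$.

The first two are immediate. For (F3), let $H$ be the finite stabilizer of $z$. Then $W_z$ is a quotient, hence a summand, of $\operatorname{Ind}_N^HW_z$, which is a multiple of $\operatorname{Ind}_N^H\omega$.

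If $\bar G_k$ acts freely on a set $Z$ of bounded density, let $1_Z$ be the free insulator with one orbital at each point of $Z$.

**Lemma 2.** *Given $r,c>0$ and the constants in (1) for $P$, there is an integer $\ell\ge1$ with the following property. Suppose $Z$ is $\ell$-separated, $\bar G_k$ acts freely on it, and $\|\chi(B(z,r))P\|\ge c$ for all $z\in Z$. Then $1_Z\preceq P$.*

*Proof.* The top eigenspace of the compact operator $\chi(B(z,r))P\chi(B(z,r))$ contains an orbital. Let $\xi_z$ be its inclusion. Then $\phi_z=P\xi_z/\|P\xi_z\|$ is an $N$-equivariant isometry with $\|\chi_x\phi_z\|\le C'e^{-\mu|x-z|}$.

Make this choice on orbit representatives and extend by $G_k$. The resulting map $T:1_Z\to P$ is local. By Schur's test, $\|T^*T-1\|\le1/2$ for large $\ell$. Apply Lemma 1(3). ∎

## 3. Cancellation

From now on $m=3^d$.

**Lemma 3 (general position).** *Let $F$ be free. Every local equivariant map $T:F\to mF$ is a norm limit of local equivariant maps that are bounded below.*

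*Proof.* We may assume that $T$ has range at most $r$, with $r\ge1$. For $S\subset\mathbb R^d/G_k$, let $n(S)$ be the number of free orbits of $F$ located in $S$. Write $\chi(S)$ for the projection associated with the preimage of $S$. All balls are closed.

*Step 1: a covering.* We have $n(B(x,\rho))\le C\rho^d$ for $\rho\ge1$, with $C$ independent of $k$. Since $m>2^d$, there is an $R$, independent of $k$, such that every occupied point $x$ has a radius $\rho_x\in\{r,2r,4r,\dots\}\cap[r,R]$ with
$$n(B(x,2\rho_x))\le m\,n(B(x,\rho_x)).\tag{2}$$
Indeed, failure at $j$ consecutive radii starting from $r$ gives $m^j\le C(2^jr)^d$.

Select disjoint balls $U_i$ among the $B(x,\rho_x)$ by taking maximal disjoint families, largest radii first. Every $B(x,\rho_x)$ meets a selected ball of radius at least $\rho_x$. Hence the doubled balls $2U_i$ cover all occupied points. They have bounded overlap, because their centres are distinct occupied points and their radii are at most $2R$.

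*Step 2: finite blocks.* Take $k$ so large that all nonzero translations in $\bar G_k$ are longer than $4Rp$. The preimage of $2U_i$ is a union of Euclidean balls centred on an orbit. Each connected component contains at most $p$ of these balls. Otherwise there would be $p+1$ distinct orbit points within distance $4Rp$ of one another, and two of them would differ by a translation in $\bar G_k$.

Since $U_i$ has radius at least $r$, the operator $T_i=\chi(U_i)T$ equals $T_i\chi(2U_i)$. For the same reason, it is block diagonal with respect to these components.

Fix a component and let $H\subset G_k$ be its finite stabilizer. The corresponding block is an $H$-equivariant map
$$n(2U_i)\cdot\operatorname{Ind}_N^H\omega\ \longrightarrow\ m\,n(U_i)\cdot\operatorname{Ind}_N^H\omega.$$
By (2) and complete reducibility, its kernel embeds equivariantly in its cokernel. So the partial isometry in its polar decomposition extends to an $H$-equivariant isometry.

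Transport this isometry to the other components by $G_k$. We obtain an equivariant isometry $V_i:\chi(2U_i)F\to\chi(U_i)\,mF$ of range at most $4Rp$, with $T_i=V_i|T_i|$.

*Step 3: the perturbation.* By bounded overlap, $V=\sum_iV_i$ is bounded. It is equivariant and has finite range. Since the $U_i$ are disjoint, for every $\varepsilon>0$,
$$\|(T+\varepsilon V)\xi\|^2\ge\sum_i\|V_i(|T_i|+\varepsilon)\chi(2U_i)\xi\|^2\ge\varepsilon^2\sum_i\|\chi(2U_i)\xi\|^2\ge\varepsilon^2\|\xi\|^2.\qquad∎$$

The next step is the classical stable-rank argument of Bass, brought to C\*-algebras by Rieffel [Ri].

**Lemma 4.** *If $F$ is free, $mF\preceq P$, and $P\oplus nF\simeq Q\oplus nF$, then $P\simeq Q$.*

*Proof.* By induction it suffices to treat $n=1$. Write the equivalence as
$$\begin{pmatrix}a&u\\ b&v\end{pmatrix}:Q\oplus F\to P\oplus F.$$
Apply Lemma 3 to the component of $u:F\to P$ in a summand $mF$ of $P$. After a small perturbation, $u$ is bounded below and the matrix is still invertible.

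Now $w=(u^*u)^{-1}u^*$ is a local left inverse of $u$, and
$$\begin{pmatrix}1&0\\ (1-v)w&1\end{pmatrix}\begin{pmatrix}a&u\\ b&v\end{pmatrix}=\begin{pmatrix}a&u\\ b'&1\end{pmatrix}$$
is invertible. Its Schur complement $a-ub':Q\to P$ is therefore invertible. It is also local and equivariant, so Lemma 1(3) applies. ∎

**Lemma 5.** *If $F$ and $F'$ are free and $F\preceq F'$, then $F'\simeq F\oplus F''$ with $F''$ free.*

*Proof.* By Lemma 1(2) there is an injective equivariant map $F\to F'$ of some finite range $r$. Let $S$ be a finite set of free orbits of $F$. Let $S'$ be the finite set of free orbits of $F'$ within distance $r$ of $S$.

Put $v(\rho)=\#\{\bar g\in\bar G_k:|\bar g0|\le\rho\}$. Comparing dimensions in large Euclidean balls gives
$$|S|\,v(\rho-c)\le|S'|\,v(\rho+c),$$
with $c$ independent of $\rho$. Since $v$ grows at most polynomially, $\liminf_{\rho\to\infty} v(\rho+c)/v(\rho-c)=1$. Hence $|S|\le|S'|$.

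Hall's marriage theorem for locally finite graphs now matches the free orbits of $F$ with distinct free orbits of $F'$ at distance at most $r$. Apply (F1). ∎

**Proposition 6 (cancellation).** *Let $F$ be free and $mF\preceq P$. If $P\oplus nF$ is equivalent to a free insulator for some $n$, then so is $P$.*

*Proof.* Lemma 5 gives $P\oplus nF\simeq F''\oplus nF$ with $F''$ free. Lemma 4 gives $P\simeq F''$. ∎

## 4. Proof of Theorem C

We prove the following for an arbitrary tower: *if $P$ is space-filling and $P\oplus A\simeq B$ with $A,B$ atomic, then $P$ is equivalent to an atomic insulator.*

By (F3) we may assume that $A$ is free. Take $\ell$ from Lemma 2. We will choose $\rho$ large, and then $k$ so large that nonzero translations in $\bar G_k$ are longer than $2\ell+12\rho$. The constants $c,C$ below do not depend on $\rho$ or $k$.

**The high-symmetry region is thin.** Consider the invariant set
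$$\Sigma=\{x:|\bar gx-x|<\ell\text{ for some }1\ne\bar g\in\bar G_k\}.$$
Suppose two elements with the same linear part both contribute to $\Sigma$ inside a ball of radius $3\rho$. They differ by a translation of length less than $2\ell+12\rho$, so they are equal. No translation contributes. An element with nontrivial linear part contributes a subset of a slab of width $C$. So in any ball of radius $3\rho$, the set $\Sigma$ lies in at most $p$ slabs of width $C$.

Let $\{x_i\}$ be a maximal $3\rho$-separated subset of $\mathbb R^d/G_k$. The balls $B(x_i,\rho)$ are disjoint and the balls $B(x_i,3\rho)$ cover. Let $F$ consist of one free orbit at each $x_i$.

Write $B=B_s\oplus B_f$, where $B_s$ is the part located in $\Sigma$. Then $B_f$ is free by (F2). By (F3), (F1) and the slab bound, there is an atomic $B_s'$ with
$$B_s\oplus B_s'\simeq n_1F,\qquad n_1\le C\rho^{d-1}.\tag{3}$$

**$P$ contains many copies of $F$.** Let $Z$ be a maximal invariant $\ell$-separated subset of $\mathbb R^d\setminus\Sigma$. The action on $Z$ is free, so $1_Z\preceq P$ by Lemma 2.

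Every point outside $\Sigma$ lies within distance $\ell$ of $Z$, since otherwise its orbit could be added. Comparing volumes, each Euclidean ball of large radius $\rho$ contains at least $c\rho^d$ points of $Z$. At most $p$ of them belong to any one orbit. By (F1),
$$n_2F\preceq P,\qquad n_2=\lfloor c\rho^d/p\rfloor.\tag{4}$$

**Conclusion.** Choose $\rho$ with $n_2\ge n_1+m$. By (3) and (4), $P\simeq B_s\oplus P'$ with $mF\preceq P'$. By (F1), $A\oplus A''\simeq n_3F$ for some $n_3$ and some free $A''$.

Add $B_s'\oplus A''$ to both sides of $P'\oplus B_s\oplus A\simeq B_s\oplus B_f$. This gives
$$P'\oplus(n_1+n_3)F\simeq n_1F\oplus B_f\oplus A''.$$
The right side is free. By Proposition 6, $P'$ is equivalent to a free insulator. Hence $P\simeq B_s\oplus P'$ is equivalent to an atomic one.

The constant tower gives part 1.

For part 2, a nonzero $P$ is space-filling by periodicity, so it remains to construct a tower. For each linear part $L$ choose $(L,b_L)\in\bar G$, and put $s=\sum_Lb_L$. Summing $b_{LL'}\equiv b_L+Lb_{L'}\pmod\Gamma$ over $L'$ gives $s\equiv pb_L+Ls$. So after moving the origin to $s/p$, all translation parts lie in $p^{-1}\Gamma$.

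Dilation by $p+1$ then conjugates $(L,b)$ to $(L,(p+1)b)$, which again lies in $\bar G$. Let $\bar G_k$ be the conjugate of $\bar G$ by dilation by $(p+1)^k$, and let $G_k$ be its preimage in $G$. This is the required tower. ∎

## 5. The obstruction group and Theorem A

In the rest of the paper $G=N$, so every atomic insulator is free.

### 5.1 Reduction to the support of the material

**Lemma 7.** *For every insulator $P$ there are $Y\subset\mathbb Z^d$ and $n$ such that $P\simeq P_0\oplus P_1$, with $P_0$ atomic and*
$$m1_Y\preceq P_1\preceq n1_Y.\tag{5}$$
*If $P$ is space-filling, one can take $P_0=0$ and $Y$ a sublattice of finite index.*

*Proof.* *Step 1: discretization.* Put $\varepsilon=1/100$. Let $E_x$ be the spectral projection of $P_{xx}$ for $(\delta^2,1]$, and let $E=\sum_xE_x$. The ranks of the $E_x$ are at most $C\delta^{-2}$, and
$$\|((1-E)P)_{xy}\|\le\min(\delta,Ce^{-\mu|x-y|}).$$
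By Schur's test we may fix $\delta$ with $\|(1-E)P\|\le\varepsilon$.

Let $Y_0=\{y:E_y\ne0\}$. For $y\in Y_0$ choose a unit vector $v_y\in\operatorname{Ran}E_y$ and put $\phi_y=Pv_y/\|Pv_y\|$. Then $\|\chi_x\phi_y\|\le C\delta^{-1}e^{-\mu|x-y|}$. For large $r$, the operator and vectors
$$K=\sum_{|x-y|\le r}E_xPE_y,\qquad \xi_y=\sum_{x:\,|x-y|\le r}E_x\phi_y$$
therefore satisfy $\|K-P\|\le3\varepsilon$ and $\|\xi_y-\phi_y\|\le2\varepsilon$.

Let $P'$ be the spectral projection of $K$ for $(1/2,\infty)$. It is local, $P'\le E$, and $\|P'-P\|\le6\varepsilon$. Hence $P'\simeq P$, by Lemma 1(3) applied to $P'P$. Also $\|P'\xi_y\|\ge1/2$.

Regard $\operatorname{Ran}E_x$ as placed at $x$. Then $P'\preceq n'1_{Y_0}$ for some $n'$. If $P$ is space-filling, Lemma 2 gives $1_{\ell\mathbb Z^d}\preceq P$, and $Y=m\ell\mathbb Z^d$ satisfies (5) with $P_1=P$.

*Step 2: the general case.* Join points of $Y_0$ at distance at most $r$, and call the connected components *clusters*. Both $K$ and $P'$ are block diagonal over clusters. Each $\xi_y$ is supported in the cluster of $y$.

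Take $\ell$ from Lemma 2 for $r$, $c=1/2$ and the decay constants of $P'$. Put $h=m(\ell+r)$. The part of $P'$ on clusters of diameter at most $2h$ is equivalent to an atomic insulator $P_0$: place the range of each block at one point of its cluster.

Let $P_1$ be the part on the union $Y_1$ of the other clusters. It has the same decay constants as $P'$, and $\|\chi(B(y,r))P_1\|\ge1/2$ for $y\in Y_1$.

Let $Y$ be a maximal $(2h+\ell)$-separated subset of $Y_1$. By (F1), $P_1\preceq n1_Y$ for some $n$. The cluster of each $y\in Y$ leaves $B(y,h)$ by steps of length at most $r$. So it contains points $y_1,\dots,y_m$ with
$$j(\ell+r)-r<|y_j-y|\le j(\ell+r).$$
The set $Z$ of all these points is $\ell$-separated. Hence $m1_Y\simeq1_Z\preceq P_1$. ∎

### 5.2 A K-theoretic criterion

Say that a function is *supported near $Y$* if its support lies within bounded distance of $Y$. Let $D\subset\ell^\infty(\mathbb Z^d;\mathbb F)$ be the closure of the algebra of such functions, and let $t_j$ be the translations.

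For $S\subset\{1,\dots,d\}$ put $\mathcal A_S=D\rtimes\mathbb Z^S$, and let $\mathcal A=D\rtimes\mathbb Z^d$. Concretely, $\mathcal A$ is the closure of the equivariant finite-range operators on $\ell^2(\mathbb Z^d;\omega)$ supported near $Y$. Define
$$\mathcal O_Y^{\mathbb F}=\operatorname{coker}\big(K_0(D)\to K_0(\mathcal A)\big).$$

**Proposition 8.** *An insulator $P_1$ satisfying (5) is equivalent to an atomic insulator if its class in $\mathcal O_Y^{\mathbb F}$ vanishes.*

*Proof.* By (5) we may regard $P_1$ as a projection in $M_n(\mathcal A)$. Every element of $K_0(D)$ is a difference of atomic insulators supported near $Y$.

Let $e_R$ be the indicator of the $R$-neighbourhood of $Y$. The unital algebras $e_R\mathcal Ae_R$ have dense union in $\mathcal A$. By continuity of $K_0$, the hypothesis gives a Murray–von Neumann equivalence between $P_1\oplus A$ and $B$, with $A,B$ atomic and supported near $Y$. By Lemma 1(3), $P_1\oplus A\simeq B$.

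By (F1) we can add an atomic insulator to both sides so that $A$ becomes a multiple of $1_Y$. Apply Proposition 6 with $F=1_Y$. ∎

If $Y$ is relatively dense, then $D=\ell^\infty(\mathbb Z^d;\mathbb F)$, and we write $\mathcal O^{\mathbb F}$ for $\mathcal O_Y^{\mathbb F}$. By Lemma 7, every insulator has a class in $\mathcal O^{\mathbb F}$, and atomic insulators have class zero. Thus, **in every dimension, a space-filling insulator has an $N$-symmetric Wannier basis if and only if its class in $\mathcal O^{\mathbb F}$ vanishes.**

### 5.3 Computation for $d\le3$

The technique here is standard; compare [Ke, EM, FA]. We use the Pimsner–Voiculescu exact sequence for a real or complex C\*-algebra $\mathcal B$ with an automorphism $t$ [PV, Sch]:
$$K_q(\mathcal B)\xrightarrow{1-t}K_q(\mathcal B)\to K_q(\mathcal B\rtimes\mathbb Z)\xrightarrow{\partial}K_{q-1}(\mathcal B)\xrightarrow{1-t}K_{q-1}(\mathcal B).$$
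It is natural for equivariant homomorphisms, and $\partial$ is the boundary map of the Toeplitz extension. Write $\partial_j$ for the boundary map in direction $j$.

The algebra $D$ is an inductive limit of finite sums of copies of $\mathbb F$. So $K_q(D)$ consists of the functions $\mathbb Z^d\to K_q(\mathbb F)$ that take finitely many values and are supported near $Y$. The coefficient groups are:

| $\mathbb F$ | $K_{-1}$ | $K_{-2}$ | $K_{-3}$ |
|---|---|---|---|
| $\mathbb R$ | $0$ | $0$ | $0$ |
| $\mathbb C$ | $0$ | $\mathbb Z$ | $0$ |
| $\mathbb H$ | $0$ | $\mathbb Z_2$ | $\mathbb Z_2$ |

For $D=\ell^\infty$, the function $\partial_1\cdots\partial_d[P]$ is translation invariant, hence a constant in $K_{-d}(\mathbb F)$. This is the *strong invariant* of $P$, as in [Ke].

Put $M=K_{-2}(D)$, and let superscripts denote invariants. Since $K_{-1}(D)=0$, the map $K_0(D)\to K_0(\mathcal A_1)$ is onto, and $\partial_1:K_{-1}(\mathcal A_1)\to M^{t_1}$ is an isomorphism. A second application of the sequence shows that
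$$K_0(D)\to K_0(\mathcal A_{12})\xrightarrow{\partial_1\partial_2}M^{t_1,t_2}\to0\tag{6}$$
is exact.

Hence $\mathcal O_Y^{\mathbb F}=0$ for $d=1$. For $d=2$, it vanishes unless $Y$ is relatively dense. In that case the strong invariant identifies it with $K_{-2}(\mathbb F)$.

For $d=3$ put $M_1=M$, $M_2=M^{t_1}$, $M_3=M^{t_1,t_2}$, and $C_j=M_j/(1-t_j)M_j$. The Pimsner–Voiculescu sequence and (6) give exact sequences
$$\begin{aligned}
0&\to C_3\to\mathcal O_Y^{\mathbb F}\xrightarrow{\partial_3}K_{-1}(\mathcal A_{12}),\\
0&\to C_2\to K_{-1}(\mathcal A_{12})\xrightarrow{\partial_2}K_{-2}(\mathcal A_1),\\
0&\to C_1\to K_{-2}(\mathcal A_1)\xrightarrow{\partial_1}K_{-3}(D).
\end{aligned}\tag{7}$$

**Lemma 9.** *For $d\le3$ and every $Y$, the group $\mathcal O_Y^{\mathbb R}$ is zero, $\mathcal O_Y^{\mathbb H}$ is torsion, and $\mathcal O_Y^{\mathbb C}$ is torsion-free.*

*Proof.* The cases $d\le2$ are done. For $d=3$, the first two claims follow from (7) and the table. For the third, it suffices to show that each $C_j$ is torsion-free.

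Suppose $nf=(1-t_j)g$ with $f,g\in M_j$ and $n\ge1$. Let $g'$ be the pointwise remainder of $g$ modulo $n$. Then $g'\in M_j$, and $g'$ is $t_j$-invariant. So $f=(1-t_j)\big((g-g')/n\big)$. ∎

**Proof of Theorem A.** Apply Lemma 7 with $N=\langle i,\Theta\rangle$. If $\Theta^2=1$, then $\mathcal O_Y^{\mathbb R}=0$, and Proposition 8 gives a real Wannier basis.

If $\Theta^2=-1$, forget $\Theta$. Each orbital becomes two complex orbitals, so (5) still holds with $2n$ in place of $n$. The complex class of $P_1$ is the image of its quaternionic class under the homomorphism $\mathcal O_Y^{\mathbb H}\to\mathcal O_Y^{\mathbb C}$ induced by $\mathbb H\subset M_2(\mathbb C)$. This homomorphism is zero by Lemma 9. Apply Proposition 8 over $\mathbb C$. ∎

Now let $d=3$ and $D=\ell^\infty$. Taking partial sums in direction $j$ shows:

> **(∗)** A function $f\in M_j$ lies in $(1-t_j)M_j$ if and only if its sums over segments in direction $j$ take finitely many values. The same holds with $M$ in place of $M_j$.

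**Proof of Theorem B(3).** The strong invariant vanishes on atomic insulators, which gives necessity. For $d=2$, sufficiency follows from (6), Lemma 7 and Proposition 8.

For $d=3$, functions in $M$ take values in $\mathbb Z_2$, so all $C_j$ vanish by (∗). By (7), $\partial_1\partial_2\partial_3$ is then injective on $\mathcal O^{\mathbb H}$. Apply Proposition 8. ∎

For $\mathbb F=\mathbb C$, put $\nu_1=\partial_2\partial_3$, $\nu_2=\partial_1\partial_3$ and $\nu_3=\partial_1\partial_2$. These are maps
$$\nu_j:\mathcal O^{\mathbb C}\to K_{-2}(\mathcal A_j)=M/(1-t_j)M.$$

**Lemma 10.** *If $x\in\mathcal O^{\mathbb C}$ and $\nu_1x=\nu_2x=\nu_3x=0$, then $x=0$.*

*Proof.* By (∗), each map $C_j\to M/(1-t_j)M$ is injective. Since $\nu_1x=0$, (7) gives $\partial_3x\in C_2$. By naturality for $D\subset\mathcal A_2$, its image in $M/(1-t_2)M$ is $\nu_2x=0$. So $\partial_3x=0$, and $x\in C_3$. By naturality for $D\subset\mathcal A_3$, the image of $x$ in $M/(1-t_3)M$ is $\nu_3x=0$. ∎

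## 6. Hall conductance and Theorem B

Here $\mathbb F=\mathbb C$ and $D=\ell^\infty$. The next lemma is a form of the bulk–edge identity (compare [Ki, Appendix C]), with an error bounded uniformly over all slabs.

**Lemma 11.** *If $d=3$ and $f\in M$ represents $\nu_3[P]$, then*
$$\sigma_3(P;a,J)=\pm\sum_{n\in J}f(a,n)+O(1),$$
*uniformly in $a$ and $J$. The same holds in the other two directions. If $d=2$, then $\sigma(P)=\pm\partial_1\partial_2[P]$. The signs depend only on conventions.*

*Proof.* Take $d=3$.

*Step 1: a trace.* Consider families $S=(S^a)_{a\in\mathbb Z^2}$ of operators satisfying (1) uniformly in $a$. A single operator is viewed as a constant family. Say that $S$ is *concentrated* near sets $\Pi^a$ if, in trace norm and for some $C,\mu>0$,
$$\|S^a_{xy}\|_1\le Ce^{-\mu|x-y|-\mu\operatorname{dist}(x,\Pi^a)}.$$
Such families form an ideal. Let $\mathcal I_j$ be the ideal for the planes $x_j=a_j$, and let $\mathcal I$ be the ideal for the lines $\{a\}\times\mathbb R$. Then $\mathcal I$ contains $\mathcal I_1\mathcal I_2$, $\mathcal I_2\mathcal I_1$, $[\Lambda_1,\mathcal I_2]$ and $[\Lambda_2,\mathcal I_1]$.

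We have $\|P_{xy}\|_1\le\|\chi_xP\|_2\|P\chi_y\|_2\le C$. Since $P=P^2$,
$$\|P_{xy}\|_1\le C\sum_z\min(\|P_{xz}\|,\|P_{zy}\|),$$
which decays exponentially. Therefore $[\Lambda_j,P]\in\mathcal I_j$. With $L_j=P\Lambda_jP$, it follows that
$$[L_1,L_2]=P[[\Lambda_1,P],[\Lambda_2,P]]P\in\mathcal I.\tag{8}$$

For $S\in\mathcal I$, let $\tau(S)$ be the function $(a,J)\mapsto\operatorname{Tr}(\chi(\{x_3\in J\})S^a)$, taken modulo bounded functions. We have
$$\operatorname{Tr}\big(\chi(\{x_3\in J\})[S,T]\big)=\sum_{x,y}\big(1_J(x_3)-1_J(y_3)\big)\operatorname{Tr}(S_{xy}T_{yx}).$$
Only pairs straddling an endpoint of $J$ contribute. Hence $\tau(ST)=\tau(TS)$ if $S\in\mathcal I$, and also if $S\in\mathcal I_1$ and $T\in\mathcal I_2$. In addition, $\tau$ vanishes on $[\Lambda_1,\mathcal I_2]$ and $[\Lambda_2,\mathcal I_1]$, because their diagonal blocks vanish.

*Step 2: invariance under equivalence.* Let $V$ be local, with $V^*V=P$ and $VV^*=Q$. Then
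$$V^*(Q\Lambda_jQ)V=L_j+R_j,\qquad R_j=V^*[\Lambda_j,V]P\in P\mathcal I_jP.$$
We have $\tau([R_1,R_2])=0$. Also $[R_1,L_2]=P[R_1,\Lambda_2]P$, while $(1-P)[R_1,\Lambda_2](1-P)=0$. So $\tau([R_1,L_2])=\tau([R_1,\Lambda_2])=0$, and similarly $\tau([L_1,R_2])=0$.

Thus $\tau([L_1,L_2])$ depends only on the equivalence class of $P$. By Lemma 7 we may assume that $P$ acts on $\ell^2(\mathbb Z^3;\mathbb C^n)$.

*Step 3: the boundary maps.* On the lattice, translating each $S^a$ by $-a$ identifies the closure of $\mathcal I$ with $\mathcal A_3\otimes\mathcal K(\ell^2(\mathbb Z^2;\mathbb C^n))$, where $\mathcal K$ denotes the compact operators. Under this identification, constant families give the regular representation of $\mathcal A=\mathcal A_3\rtimes\mathbb Z^2$. The $\Lambda_j$ are the half-space projections defining its Toeplitz extensions.

By the proof of Lemma 1(1) and the ideal property, $\mathcal I$ and its matrix algebras are closed under holomorphic functional calculus. So $K_0(\mathcal I)=K_0(\mathcal A_3)$, and $\tau$ induces a homomorphism $\tau_*$ on this group. Evaluating on diagonal projections shows that $\tau_*$ sends the class of $f\in M$ to $\sum_{n\in J}f(a,n)$.

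Up to sign, $\partial_2[P]$ is represented by $U=e^{2\pi iL_2}$. Here $U-1\in\mathcal I_2$, because it is an entire function of $L_2$ times $L_2-L_2^2=P\Lambda_2(1-P)\Lambda_2P$.

Next, $\partial_1[U]$ is the index class of $w=\Lambda_1U\Lambda_1$. The defects $S_0=\Lambda_1-w^*w$ and $S_1=\Lambda_1-ww^*$ lie in $\mathcal I$. The standard idempotent formula for the index gives
$$\pm\tau_*\nu_3[P]=\tau(S_0^2)-\tau(S_1^2)=\tau(S_0)-\tau(S_1)=\tau(U\Lambda_1U^*-\Lambda_1).$$
The second equality uses $S_0-S_0^2=w^*S_1w$ and $S_1-S_1^2=S_1ww^*$. For the third, put $T=(1-\Lambda_1)U\Lambda_1\in\mathcal I$. Then $S_0=T^*T$, and the diagonal corners of $U\Lambda_1U^*-\Lambda_1$ are $-S_1$ and $TT^*$.

Finally, $U$ commutes with $P$ and is the identity on $\operatorname{Ran}(1-P)$. So the last trace equals
$$\tau(UL_1U^*-L_1)=\tau\Big(i\int_0^{2\pi}e^{itL_2}[L_2,L_1]e^{-itL_2}\,dt\Big)=-2\pi i\,\tau([L_1,L_2]).$$
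The bounded errors in the trace property are uniform in $t$, so they may be integrated. This proves the case $d=3$.

For $d=2$, omit the third coordinate and let $\tau(S)$ be the function $a\mapsto\operatorname{Tr}S^a$. All the identities are then exact. ∎

**Proof of Theorem B(2).** By Lemma 11 and (∗), the three slab conductances are bounded if and only if all $\nu_j[P]$ vanish. By Lemma 10, this holds if and only if $[P]=0$ in $\mathcal O^{\mathbb C}$. Apply the criterion of §5.2. ∎

**Proof of Theorem B(1).** If $P$ has a Wannier basis, then $\sigma(P)=0$ by Lemma 11. Conversely, suppose $\sigma(P)=0$, and take $Y$ and $P_1$ from Lemma 7. If $Y$ is not relatively dense, then $\mathcal O_Y^{\mathbb C}=0$. Otherwise, (6) and Lemma 11 identify the class of $P_1$ with $\pm\sigma(P)=0$. In both cases Proposition 8 applies.

The Chern marker is the limit as $R\to\infty$ of
$$\frac{2\pi i}{4R^2}\operatorname{Tr}\big(\chi([-R,R)^2)\,P[[X_1,P],[X_2,P]]P\big).\tag{9}$$
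Replacing $a\in\mathbb R^2$ by its integer part changes $L_j$ by an element of $P\mathcal I_jP$. By Step 2 above, $2\pi i\operatorname{Tr}[L_1,L_2]=\sigma(P)$ for all real $a$.

Since $\int[\Lambda_j,P]\,da_j=[X_j,P]$, the integral of (8) over $a\in\mathbb R^2$ is $P[[X_1,P],[X_2,P]]P$. The integrand is exponentially concentrated near $a$. So (9) equals $\sigma(P)+O(1/R)$. ∎

## 7. Proof of Theorem D

**Part 1.** The norm approximation used here is due to Rossi and Panati [RP]; we include a proof. Place a basis vector $e_\alpha$ at each centre $\gamma_\alpha$, and put $Ve_\alpha=\psi_\alpha$. Decompose $V=\sum_{j\ge0}V_j$, where
$$V_je_\alpha=\chi(\{2^j\le\langle x-\gamma_\alpha\rangle<2^{j+1}\})\psi_\alpha.$$
These vectors have norm at most $C2^{-js}$. By bounded density, for fixed $j$ each is orthogonal to all but $C2^{jd}$ of the others. Schur's test on the Gram matrix gives $\|V_j\|^2\le C2^{j(d-2s)}$.

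So for $s>d/2$, the isometry $V$ is a norm limit of finite-range operators. By Lemma 1(3), $P$ is equivalent to an atomic insulator.

**Part 2.** We adapt the idea of Bourgain's basis of $L^2(\mathbb R)$ with bounded time and frequency dispersions [Bou]. We start from a sparse localized system and spread each missing vector thinly over its members.

Put $s=d/2$. Lemma 2 gives a local isometry $V:\ell^2(\ell\mathbb Z^d)\to\operatorname{Ran}P$. Write $\phi_\gamma=Ve_\gamma$ and $Q=P-VV^*$. If $Q=0$ we are done.

Otherwise, apply Gram–Schmidt to a sequence of vectors $Qv$, with $v$ of bounded support, that is dense in $\operatorname{Ran}Q$. This gives a finite or countable orthonormal basis $(u_k)$ of $\operatorname{Ran}Q$ with $\|\langle X\rangle^su_k\|<\infty$.

Partition $\ell\mathbb Z^d$ into sets $S_k$, one for each $u_k$, such that
$$\sum_{\gamma\in S_k}\langle\gamma\rangle^{-d}=\infty.$$
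For example, give each $S_k$ infinitely many dyadic shells.

Fix $k$. Put $u=u_k$ and $b=\|\langle X\rangle^su\|\ge1$. List $S_k=\{\gamma_1,\gamma_2,\dots\}$ in order of nondecreasing length, and set
$$\varepsilon_n=b^{-1}\langle\gamma_n\rangle^{-s},\qquad c_n=\sqrt{1-\varepsilon_n^2}.$$
Starting from $r_0=u$, perform the rotations
$$\psi_{\gamma_n}=c_n\phi_{\gamma_n}+\varepsilon_nr_{n-1},\qquad r_n=-\varepsilon_n\phi_{\gamma_n}+c_nr_{n-1}.$$
Then $\psi_{\gamma_1},\dots,\psi_{\gamma_n},r_n$ is an orthonormal basis of $H_n=\operatorname{span}(u,\phi_{\gamma_1},\dots,\phi_{\gamma_n})$.

*Completeness.* For $\xi\in H_j$ and $n>j$,
$$\langle\xi,r_n\rangle=c_{j+1}\cdots c_n\langle\xi,r_j\rangle.$$
This tends to zero because $\sum\varepsilon_n^2=\infty$. So the $\psi_{\gamma_n}$ form an orthonormal basis of $\overline{\bigcup_nH_n}$. As $k$ varies, these spaces are orthogonal and span $\operatorname{Ran}P$.

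*Localization.* We have $r_{n-1}=\lambda u+V\xi$, where $|\lambda|\le1$, $\|\xi\|\le1$, and $\xi$ is supported in $|\gamma|\le|\gamma_n|$. Since $V$ is local, $\langle X\rangle^sV\langle X\rangle^{-s}$ is bounded. Therefore
$$\|\langle X-\gamma_n\rangle^s\psi_{\gamma_n}\|\le C+C\varepsilon_n\big(b+\langle\gamma_n\rangle^s\big)\le3C,$$
with $C$ independent of $n$ and $k$. ∎
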